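# The sharp Sobolev exponent for the transport of vorticity in ideal fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the incompressible Euler equations in dimension $d\ge2$ with $\nabla u\in L^{2d/(d+1)}$ in space-time obeys Cauchy's vorticity formula along almost every particle trajectory. In the plane, every weak solution with vorticity in $L^{4/3}$ is therefore Lagrangian and renormalized. The best previous exponent was $3/2$, which is optimal for the linear transport equation and had been suggested as the threshold for Euler. For $d=2,3$ we show that our space-time exponent cannot be lowered.

## 1. Introduction

### 1.1 The problem and previous results

In a smooth planar ideal flow, each particle keeps its vorticity. Rehmeier and Romito [RR] show that nonnegative weak solutions are superpositions of trajectories, under a mild integrability condition. They point out that it is open whether general weak solutions with vorticity $\omega\in L^p$, $p<2$, are *Lagrangian*, that is, transported by a flow. This is what confines their construction of nonlinear Markov processes to $p\ge 2$. The equation
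$$\partial_t\omega+\operatorname{div}(u\omega)=0,\qquad u=K_{\rm BS}*\omega, \tag{1.1}$$
where $K_{\rm BS}$ is the Biot–Savart kernel, makes sense in distributions for $\omega\in L^\infty_t(L^1\cap L^p)$ as soon as $p\ge4/3$.

The following was known.

* For $p\ge2$, all solutions in $L^\infty_tL^p_x$ are renormalized and Lagrangian, by the DiPerna–Lions theory [DL, Ey, LMN]. For smaller $p$ this holds for special solutions, such as vanishing viscosity limits [CrS]. For nonnegative vorticity and $p>3/2$ it follows from [BCD].
* The best general results are recent. On the torus, R. Colombo and Sorella [CoS] treat all solutions with $\omega\in L^\infty_tL^{3/2}_x$, and Huysmans [Hu] treats $\omega\in L^{3/2}_{t,x}$. Both use uniqueness theorems for the linear transport equation.
* The linear theory stops there. Bruè, M. Colombo and Kumar [BCK1] show that, for $p<2-1/d$, an $L^p$ density need not be transported by the flow of a $W^{1,p}$ field.
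* The same authors [BCK2] construct non-renormalized Euler solutions with $\omega\in L^\infty_tL^p_x$ for $p=1+1/6500$. Their Problem 1.5 asks for the threshold $p^*$ for renormalization, and they offer $p^*=3/2$ as a guess. This is also the exponent from which energy is known to be conserved [CLNS].

We show that the vorticity is more rigid than a passive scalar, in every dimension.

### 1.2 Results

Write $(\nabla u)_{ij}=\partial_ju_i$ and $\Omega=\operatorname{Curl}u=\nabla u-\nabla u^T$, and set
$$p_d=\frac{2d}{d+1},\qquad\text{so that } p_2=\frac43,\quad p_3=\frac32 .$$
A *weak solution* is a divergence-free field $u\in L^2(0,T;L^2_{\rm loc}(\mathbb R^d))$ such that
$$\iint u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)\,dx\,dt=0 \tag{1.2}$$
for all divergence-free $\varphi\in C_c^\infty((0,T)\times\mathbb R^d)$. No energy inequality is assumed.

We use the following result of [DL]. Let $u\in L^1(0,T;W^{1,1}_{\rm loc})$ be divergence free, and suppose that
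$$u\text{ is periodic in }x,\qquad\text{or}\qquad \frac{u}{1+|x|}\in L^1(0,T;L^1+L^\infty). \tag{1.3}$$
Then $u$ has a unique regular Lagrangian flow $X$. For a.e. $a$, the curve $t\mapsto X_t(a)$ is an absolutely continuous solution of $\dot X=u(t,X)$ on $[0,T]$ with $X_0=a$. Each $X_t$ preserves Lebesgue measure and is invertible up to null sets.

For a.e. $a$, the function $\nabla u(t,X_t(a))$ is integrable in $t$. We can therefore define the deformation matrix $F_t(a)$ by
$$\dot F_t=\nabla u(t,X_t(a))F_t,\qquad F_0=\mathrm{Id}.$$
It has determinant $1$.

**Theorem 1.** *Let $d\ge2$, and let $u$ be a weak solution satisfying (1.3) with $\nabla u\in L^{p_d}(0,T;L^{p_d}_{\rm loc})$. Then there is a measurable $\Omega_0$ such that*
$$F_t(a)^T\,\Omega(t,X_t(a))\,F_t(a)=\Omega_0(a)\qquad\text{for a.e. }(t,a). \tag{1.4}$$

For $d=2$, (1.4) says that $\omega(t,X_t(a))=\omega_0(a)$. For $d=3$ it is Cauchy's formula $\omega(t,X_t(a))=F_t(a)\omega_0(a)$. In every dimension, irrotational fluid stays irrotational. Hence a solution in this class that belongs to $L^2((0,T)\times\mathbb R^d)$ and vanishes on a time interval vanishes identically.

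**Corollary 2.** *Let $D=\mathbb R^2$ or $\mathbb T^2$. Let $\omega\in L^{4/3}((0,T)\times D)$, with zero spatial mean if $D=\mathbb T^2$, and let $u=K_{\rm BS}*\omega$. Assume either that $u$ is a weak solution, or that $u\omega\in L^1((0,T)\times D)$ and (1.1) holds in distributions. Then, after a change on a null set of times:*

1. *$\omega\in C([0,T];L^{4/3})$ and $\omega(t)=\omega(0)\circ X_t^{-1}$. In particular, the distribution function of $\omega$ is conserved.*
2. *$\partial_tb(\omega)+\operatorname{div}(u\,b(\omega))=0$ for every bounded continuous $b$.*
3. *If $\omega(0)\in L^1\cap L^\infty$, then $\omega$ is Yudovich's solution.*

The corollary applies to every distributional solution of (1.1) in $L^\infty_t(L^1\cap L^p)$ with $p\ge 4/3$. It answers the question recalled in [RR] in that whole range. It also gives $p^*\le4/3$ in the problem of [BCK2], so the guess $p^*=3/2$ is false. It does not give uniqueness for general unbounded data, which is now known to fail [Ch, Co].

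The exponent in Theorem 1 is optimal in the two physical dimensions.

**Theorem 3.** *Let $d\in\{2,3\}$. There is a nonzero weak solution $u\in L^2(\mathbb R\times\mathbb R^d)$, vanishing for $t\notin[0,1]$, such that $\operatorname{Curl}u\in L^1(\mathbb R\times\mathbb R^d)$ and $u,\nabla u\in L^q(\mathbb R\times\mathbb R^d)$ for every $1<q<p_d$.*

On the time interval $(-1,2)$, this solution has a regular Lagrangian flow and violates (1.4).

We leave two questions open. The sharpness in Theorem 3 is on the space-time scale $L^q_{t,x}$; on the scale $L^\infty_tL^q_x$ we prove only the upper bound $p^*\le4/3$. We also make no claim about conservation of energy for $4/3\le p<3/2$.

### 1.3 The idea

Suppose that the momentum of every eddy is at most $I$. The vorticity averaged at scale $\ell$ is then at most $I\ell^{-d-1}$. It is also at most the maximal function $M\Omega$. Summing over scales gives
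$$|u|^2\lesssim I^{2/(d+1)}(M\Omega)^{p_d}.$$
Conversely, momentum changes only through the flux $u\otimes u$. For an eddy of size $\ell$ this suggests
$$I\lesssim I^{2/(d+1)}\,\ell^{-1}\int\!\!\int_{B_\ell}(M\Omega)^{p_d}\,dx\,dt .$$
Since $2/(d+1)<1$, this bounds $I$ if the last factor is bounded.

That factor is large only near a set of small one-dimensional Hausdorff content. The vorticity equation has a *double* divergence structure, so a piecewise affine test function sees the flux only on the faces of its triangulation. A randomly translated triangulation misses the bad set with positive probability. This step is not available for a passive scalar.

The tools are classical: Hedberg's pointwise interpolation [He], random grids as in Federer and Fleming [FF], and a Campanato iteration. We use maximal functions along trajectories as in Crippa and De Lellis [CD], and blow up along trajectories as in Vasseur [Va].

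Theorem 3 is a short adaptation of known convex integration ideas. It uses travelling vortices and time averaging from [BCK2], Hill's vortex as in [NW], and concentration in time as in Cheskidov and Luo [CL]. See [LQZZ] for related exponents in the hyperdissipative Navier–Stokes equations.

### 1.4 Notation

Constants $c,C$ depend only on $d$ unless indicated otherwise. We write $\langle f\rangle_B$ for the mean of $f$ over $B$, and $M$ for the centred maximal operator in space. Divergences of matrices are taken by rows, so $\Delta V=\operatorname{div}\operatorname{Curl}V$ when $\operatorname{div}V=0$.

For a kernel $\phi$, put $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$. Fix a radial $\eta\in C_c^\infty(B_{1/20})$ with $\eta\ge0$ and $\int\eta=1$. By Newton's theorem, $\eta_{1/2}-\eta=\Delta\psi$ for some $\psi\in C_c^\infty(B_{1/20})$. At a Lebesgue point $x$ of a locally integrable $V$, telescoping gives
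$$V(x)=V*\eta_{\ell_0}(x)+\sum_{\ell=\ell_0,\ell_0/2,\dots}\ell^2\,(\Delta V)*\psi_\ell(x). \tag{1.5}$$
We use the weak norms
$$\|V\|_{*,s}=\sup\Big\{\Big|\int Vk\Big|:\ k\in C^2_c(B_s),\ \|\nabla^2k\|_\infty\le1\Big\}.$$
In Sections 2 and 3, $p=p_d$.

## 2. The local estimate

In the next proposition, $\Theta$ will be the vorticity in a moving frame and $v$ the velocity relative to that frame. The norm $\|v\|_{L^2}$ is assumed finite, but it does not enter the estimate.

**Proposition 4.** *On $Q=(0,1)\times B_1$, let $v\in L^2$ and $\Psi\in L^1$ be vector fields, and let $\Theta\in L^p$ and $\Sigma\in L^1$ be matrix fields. Assume:*

**(H1)** *$\partial_t\Theta=\operatorname{Curl}(\operatorname{div}\Sigma+\Psi)$ in $\mathcal D'(Q)$, and $|\Sigma|\le2|v|^2$.*

**(H2)** *For a.e. $t$ there is a matrix $\Phi$ with $|\Phi-\mathrm{Id}|\le1/2$ such that*
$$\Delta_x\big[v(t,\Phi^{-1}x)\big]=\operatorname{div}_x\big[\Phi^{-T}\Theta(t,\Phi^{-1}x)\Phi^{-1}\big]\quad\text{in }\mathcal D'(\Phi B_1).$$

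*Let $\alpha\in L^p(0,1)$ be matrix valued. Put $\bar\alpha=\int_0^1\alpha\,dt$, $\Theta^\circ=(\Theta-\alpha)1_{B_1}$ and $g(t)=\|\Theta^\circ(t)\|_{L^1}$. Suppose that*
$$H\ \ge\ \int_0^1\|v(t)\|_{*,1}^2\,dt+\|\Psi\|_{L^1(Q)}+\|\Theta^\circ\|_{L^1(Q)}+\|\Theta^\circ\|_{L^p(Q)}^{p/(p-1)} .$$
*Then, for a.e. $t$ and all $k\in C_c^2(B_{1/8})$ with $\|\nabla^2k\|_\infty\le1$,*
$$\Big|\int(\Theta(t)-\bar\alpha)k\Big|\le C\big(H+H^{1-1/d}g(t)^{1/d}\big), \tag{2.1}$$
$$\Big|\int\Theta(t)k\Big|\le CH^{\frac1{d+1}}g(t)^{\frac d{d+1}}\qquad\text{if }\int k=0. \tag{2.2}$$

**Proof.** We may assume $H>0$. Fix Borel representatives for which $|\Sigma|\le2|v|^2$ everywhere. Set
$$\nu=\frac2{d-1},\qquad h=H^{p-1},\qquad N=2d+4,\qquad \rho(y)=1-|y| .$$
Since $(1+\nu)(p-1)=1$, we have $H=h^{1+\nu}$. Let
$$f(y)=\int_0^1|v(t,y)|^2dt,\qquad G(t,\cdot)=M\Theta^\circ(t,\cdot).$$
Choose $\varepsilon>0$ with $\varepsilon\int_{B_1}f\le h$, and define
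$$\mu=\Big(\int_0^1G^p\,dt+\varepsilon f+h\Big)1_{B_1},\qquad \lambda(y)=\sup_{s>0}\frac{\mu(B_s(y))}{s},$$
where $\mu(B)=\int_B\mu$. The maximal theorem gives $\int\mu\le Ch$. The function $\lambda$ is finite a.e., and taking $s=2$ shows that $\lambda\ge ch$ on $B_1$.

Let $K$ be the least number in $[1,\infty)$ such that
$$f\le K\rho^{-N}\lambda^\nu\mu\quad\text{a.e. in }B_1. \tag{2.3}$$
It exists because $f\le\mu/\varepsilon$ and $\lambda\ge ch$. We will show that $K\le C$.

In Steps 1–3, fix $y\in B_1$ and $0<\ell\le\rho(y)/8$. Put
$$B=B_{2\ell}(y),\qquad \Lambda=\sup_{s\ge\ell}\frac{\mu(B_s(y))}s,\qquad I=K\rho(y)^{-N}\Lambda^{1+\nu}.$$
Then $ch\le\Lambda\le\lambda(y)$ and $I\ge cH$.

*Step 1: a triangulation whose faces carry little flux.* Let $0<\delta\le\delta_0$, where $\delta_0=\delta_0(d)<1/\sqrt d$ is small, and put $b=\delta\ell$. For $z\in[0,b)^d$, let $\Gamma_z$ be the union of the hyperplanes
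$$\{x_i=z_i+nb\},\qquad\{x_i-x_j=z_i-z_j+nb\}\ \ (i\ne j),\qquad n\in\mathbb Z .$$
They cut $\mathbb R^d$ into the congruent simplices of the standard Freudenthal triangulation, with vertices in $z+b\mathbb Z^d$. Choose $z$ uniformly at random. For every ball $B_s(y')$ and every Borel function $\phi\ge0$,
$$\operatorname{Prob}\big(\Gamma_z\cap B_s(y')\ne\emptyset\big)\le\frac{Cs}b,\qquad \mathbb E\int_{\Gamma_z}\phi\,d\mathcal H^{d-1}\le\frac Cb\int\phi\,dx . \tag{2.4}$$

Let $C_0\ge3$ and $\mathcal B=\{y'\in B:\lambda(y')>C_0\Lambda/\delta\}$. Each $y'\in\mathcal B$ is the centre of a ball with
$$\mu(B_s(y'))>sC_0\Lambda/\delta .$$
Its radius satisfies $s<\ell$, since otherwise $\mu(B_s(y'))\le\mu(B_{3s}(y))\le3s\Lambda$. These balls therefore lie in $B_{3\ell}(y)$. By Vitali's lemma, $\mathcal B$ is covered by countably many balls whose radii have sum at most
$$\frac{5\delta\,\mu(B_{3\ell}(y))}{C_0\Lambda}\le\frac{15\,b}{C_0}.$$
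Fix $C_0=C_0(d)$ so large that, by (2.4), $\Gamma_z$ misses $\mathcal B$ with probability at least $3/4$.

By (2.4) and Markov's inequality, $\int_{\Gamma_z\cap B}\mu\le C\Lambda/\delta$ with probability at least $3/4$. Also by (2.4), for a.e. $z$ the inequality (2.3) holds $\mathcal H^{d-1}$-a.e. on $\Gamma_z\cap B$. Finally, $\rho\ge\rho(y)/2$ on $B$. Thus, with probability at least $1/2$,
$$\int_{\Gamma_z\cap B}f\,d\mathcal H^{d-1}\le CI\delta^{-1-\nu}. \tag{2.5}$$

*Step 2: piecewise affine test functions.* Let $\mathcal V_z$ be the finite-dimensional space of continuous functions that are affine on each simplex and have compact support in $B$. The Hessian of $\varphi\in\mathcal V_z$ is a measure on $\Gamma_z$, with density bounded by the jump $|[\nabla\varphi]|$ of the gradient.

The spatial mollifications $\Sigma*\eta_s$ converge to $\Sigma$ in $L^1((0,1)\times B)$. By (2.4), a subsequence converges in $L^1((0,1)\times(\Gamma_z\cap B))$ for a.e. $z$. Fix such a $z$ for which (2.5) also holds.

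Test (H1) with $\varphi*\eta_s$ times a function of time, and pass to the limit. It follows that $t\mapsto\int\Theta(t)\varphi$ belongs to $W^{1,1}(0,1)$, and that
$$\Big|\int(\Theta(t)-\Theta(t'))\varphi\Big|\le C\|[\nabla\varphi]\|_\infty\,I\delta^{-1-\nu}+C\|\nabla\varphi\|_\infty H . \tag{2.6}$$
Since $\mathcal V_z$ is finite-dimensional, there is a single null set of times outside which (2.6) holds for all $\varphi\in\mathcal V_z$.

*Step 3: smooth test functions.* Let $k\in C_c^2(B_\ell(y))$ with $\|\nabla^2k\|_\infty\le\ell^{-d-2}$. Let $\Pi$ denote affine interpolation at the vertices. Then $\Pi k\in\mathcal V_z$, and Taylor's formula gives
$$|\Pi k-k|\le C\delta^2\ell^{-d},\qquad|\nabla\Pi k-\nabla k|\le C\delta\ell^{-d-1}.$$
The same bounds hold for $k_0=\eta_\ell(\cdot-y)$, so $\int\Pi k_0\ge1/2$ if $\delta_0$ is small. Adding to $\Pi k$ a multiple of $\Pi k_0$ with coefficient $O(\delta^2)$, we obtain $\varphi\in\mathcal V_z$ with
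$$\int\varphi=\int k,\qquad|\varphi-k|\le C\delta^2\ell^{-d},\qquad|\nabla\varphi-\nabla k|\le C\delta\ell^{-d-1}.$$
In particular $|\varphi|\le C\ell^{-d}$ and $|\nabla\varphi|\le C\ell^{-d-1}$. Since $\nabla k$ is continuous, we also have $|[\nabla\varphi]|\le C\delta\ell^{-d-1}$.

Because $k-\varphi$ has integral zero,
$$\int(\Theta(t)-\bar\alpha)k=\int\Theta^\circ(t)(k-\varphi)+\int_0^1\!\!\int(\Theta(t)-\Theta(t'))\varphi\,dt'+\int_0^1\!\!\int\Theta^\circ(t')\varphi\,dt'.$$
Write $\bar g=\langle|\Theta^\circ(t)|\rangle_B$ and $P=I\ell^{-d-1}$. The first term is at most $C\delta^2\bar g$. By (2.6) and $H\le CI$, the second is at most $C\delta^{-\nu}P$. The third is at most $C\ell^{-d}H\le CP$.

For a.e. $t$, these bounds hold for all $k$ and all $\delta=2^{-n}\delta_0$, $n\ge0$. If $\bar g\le P$, take $\delta=\delta_0$. Otherwise take $\delta$ comparable to $\delta_0(P/\bar g)^{1/(2+\nu)}$. Since $2/(2+\nu)=1-1/d$, we get
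$$\Big|\int(\Theta(t)-\bar\alpha)k\Big|\le C\big(P+P^{1-1/d}\bar g^{1/d}\big). \tag{2.7}$$
If $\int k=0$, the left side equals $|\int\Theta^\circ(t)k|\le C\bar g$. Using this when $\bar g\le P$, and (2.7) otherwise, gives
$$\Big|\int\Theta(t)k\Big|\le C\min\big\{\bar g,\ P^{1-1/d}\bar g^{1/d}\big\}\qquad\text{if }\int k=0. \tag{2.8}$$

*Step 4: the bound on $K$.* For a.e. $y\in B_1$, we have $\lambda(y)<\infty$ and $y$ is a Lebesgue point of $v(t)$ for a.e. $t$. Fix such a $y$. Apply (1.5) to $x\mapsto v(t,\Phi^{-1}x)$ at the point $\Phi y$, with $\ell_0=\rho(y)/8$.

The first term of (1.5) is at most $C\rho(y)^{-d-2}\|v(t)\|_{*,1}$. In the term of scale $\ell$, use (H2), move the divergence onto $\psi_\ell$, and change variables back. This term becomes $\ell$ times a linear combination, with bounded coefficients, of the entries of
$$\int\Theta(t,y')\,(\partial_j\psi)_\ell\big(\Phi(y-y')\big)\,dy',\qquad j=1,\dots,d.$$
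These kernels have integral zero, have compact support in $B_\ell(y)$, and have second derivatives bounded by $C\ell^{-d-2}$. So (2.8) applies to them, for a.e. $t$ and all the countably many scales.

Put $I_*=K\rho(y)^{-N}\lambda(y)^{1+\nu}$ and $G=G(t,y)$. At every scale $I\le I_*$ and $\bar g\le G$. The series in (1.5) is therefore bounded by
$$C\sum_\ell\ell\min\big\{G,\ (I_*\ell^{-d-1})^{1-1/d}G^{1/d}\big\}\le CI_*^{\frac1{d+1}}G^{\frac d{d+1}} .$$
For the last inequality, split the sum at $\ell=(I_*/G)^{1/(d+1)}$. Both parts are geometric series dominated by this scale, since $1-(d+1)(1-1/d)<0$ for $d\ge2$.

Now square and integrate in time. We have $2d/(d+1)=p$ and $2(1+\nu)/(d+1)=\nu$, so
$$f(y)\le C\rho^{-N}H+C(K\rho^{-N})^{\frac2{d+1}}\lambda^\nu\int_0^1G^p\,dt\le CK^{\frac2{d+1}}\rho^{-N}\lambda^\nu\mu .$$
Here we used $H=h^\nu h\le C\lambda^\nu\mu$. By minimality, $K\le\max\{1,CK^{2/(d+1)}\}$. Hence $K\le C$.

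*Step 5: conclusion.* Take $y=0$ and $\ell=1/8$. Then $\Lambda\le8\int\mu\le Ch$, so $P\le CH$. Also $\bar g\le Cg(t)$. Thus (2.7) gives (2.1). Since $1/d\le d/(d+1)\le1$, the minimum in (2.8) is at most $P^{1/(d+1)}\bar g^{d/(d+1)}$, which gives (2.2). ∎

## 3. Proof of Theorem 1

The equations are invariant under $u\mapsto\tau u(t_0+\tau t,x)$, so we may assume $T=1$. Two small constants $\theta,\epsilon_0>0$, depending only on $d$, are fixed below.

### Step 1: choice of a trajectory

For $0<r\le1$, put
$$m(t,a)=\sup_{0<s\le2}\langle|\nabla u(t)|\rangle_{B_s(X_t(a))},\qquad g^r(t,a)=\big\langle|\nabla u(t,\cdot)-\nabla u(t,X_t(a))|^p\big\rangle_{B_{2r}(X_t(a))}^{1/p},$$
and
$$\gamma(r,a)=\|g^r(\cdot,a)\|_{L^p(0,1)},\qquad\sigma_n(a)=\sum_{j=0}^n2^{j-n}\gamma(\theta^j,a).$$

The sets $E_R=\{a:\sup_t|X_t(a)|\le R\}$ exhaust $\mathbb R^d$ up to a null set. Since $X_t$ preserves measure, the maximal theorem gives $m\in L^p((0,1)\times E_R)$. Likewise, continuity of translations in $L^p$ shows that $\gamma(r,\cdot)$ is bounded in $L^p(E_R)$ and tends to $0$ there as $r\to0$. Hence $\sigma_n\to0$ in $L^p(E_R)$.

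By Fatou's lemma and Fubini's theorem, a.e. $a$ has the following properties:

* $m(\cdot,a)\in L^p(0,1)$;
* $\liminf_n\sigma_n(a)=0$;
* for a.e. $t$, the point $X_t(a)$ is a Lebesgue point of both $u(t)$ and $\nabla u(t)$.

Fix such an $a$ and drop it from the notation. The interval $(0,1)$ is a finite union of open intervals $J$ with $\int_Jm\,dt\le\epsilon_0$. It suffices to prove that the left side of (1.4) is a.e. constant on each of them.

Rescale $J$ to $(0,1)$. This preserves $\int_Jm\,dt$ and multiplies $\|g^r\|_{L^p(J)}$ by $|J|^{1-1/p}\le1$. We may thus assume
$$\int_0^1m\,dt\le\epsilon_0,\qquad\liminf_n\sigma_n=0 .$$

### Step 2: the moving frame

Fix $0<r\le1$, and define
$$A(t)=\nabla(u*\eta_r)(t,X_t),\qquad L(t,x)=(u*\eta_r)(t,X_t)+A(t)(x-X_t),\qquad w=u-L .$$
The affine field $L$ is divergence free, and its coefficients are in $L^2(0,1)$. Set
$$V^r(t,x)=r^{-1}w(t,X_t+rx),\qquad\beta(r)^2=\int_0^1\|V^r(t)\|_{*,2}^2\,dt<\infty .$$
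The map $u\mapsto V^r$ annihilates affine fields. Poincaré's inequality therefore gives
$$\|V^r(t)\|_{L^1(B_2)}\le C\min\{m(t),g^r(t)\}. \tag{3.1}$$
We also have $|A|\le Cm$. Poincaré's inequality on dyadic balls gives $|(u*\eta_r-u)(t,X_t)|\le Crm(t)$.

Solve
$$\dot\Phi=A\Phi,\quad\Phi(0)=\mathrm{Id},\qquad\dot\xi=A\xi+r^{-1}(u*\eta_r-u)(t,X_t),\quad\xi(0)=0 .$$
Then $\det\Phi=1$. By Gronwall's lemma, $|\Phi-\mathrm{Id}|+|\xi|\le1/100$ if $\epsilon_0$ is small. In particular
$$\xi+\Phi B_1\subset B_2,\qquad B_{1/10}\subset\xi+\Phi B_{1/8}. \tag{3.2}$$
The maps $Y_t(y)=X_t+r(\xi+\Phi y)$ satisfy $\partial_tY_t=L(t,Y_t)$. Define
$$v(t,y)=V^r(t,\xi+\Phi y),\qquad\Theta(t,y)=\Phi^T\Omega(t,Y_t(y))\Phi,\qquad\alpha(t)=\Phi^T\Omega(t,X_t)\Phi .$$
The field $V^r$ is divergence free, and
$$(\operatorname{Curl}V^r)(t,\xi+\Phi y)=\Phi^{-T}\Theta(t,y)\Phi^{-1}-(A-A^T). \tag{3.3}$$
This gives (H2).

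To check (H1), let $\phi\in C_c^\infty(Q)$ be divergence free and put $\varphi(t,x)=\Phi(t)\phi(t,Y_t^{-1}x)$. This field is divergence free and compactly supported. Both $\varphi$ and $\nabla\varphi$ are continuous, and $\partial_t\varphi\in L^2$. By mollification in time, it is admissible in (1.2). It satisfies
$$\partial_t\varphi+L\cdot\nabla\varphi=A\varphi+\Phi\,(\partial_t\phi)\circ Y_t^{-1}.$$
For a.e. $t$ we have
$$\int L\cdot A\varphi\,dx=\int\nabla\tfrac{|L|^2}2\cdot\varphi\,dx=0,\qquad\int L\cdot(w\cdot\nabla\varphi)\,dx=-\int Aw\cdot\varphi\,dx .$$
So (1.2) becomes
$$\iint u\cdot\Phi\,(\partial_t\phi)\circ Y_t^{-1}-(A-A^T)w\cdot\varphi+w\cdot(w\cdot\nabla\varphi)\ dx\,dt=0 .$$

Change variables by $x=Y_t(y)$, and put $\tilde u=r^{-1}\Phi^Tu(t,Y_t(y))$. The last identity says that $\partial_t\tilde u=\operatorname{div}\Sigma+\Psi$ against divergence-free test fields, where
$$\Sigma=-(\Phi^Tv)\otimes(\Phi^{-1}v),\qquad\Psi=-\Phi^T(A-A^T)v .$$
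Since $\operatorname{Curl}\tilde u=\Theta$, this gives (H1).

If $d=2$, then $(A-A^T)w$ is a multiple of $w^\perp$, which is a gradient because $\operatorname{div}w=0$. Hence $\operatorname{Curl}\Psi=0$. **For $d=2$ we replace $\Psi$ by $0$.**

### Step 3: applying the local estimate

Write $\beta=\beta(r)$ and $\gamma=\gamma(r)$. By (3.2),
$$\|v(t)\|_{*,1}\le C\|V^r(t)\|_{*,2},\qquad\|\Theta^\circ(t)\|_{L^p}\le Cg^r(t).$$
Since $1\le p/(p-1)\le2d$, Proposition 4 applies with
$$H=\|\Psi\|_{L^1(Q)}+C(\beta^2+\gamma+\gamma^{2d}).$$
This number is finite because $A$ and $v$ are square integrable. We claim that
$$H\le C(\beta^2+\gamma+\gamma^{2d}). \tag{3.4}$$

For $d=2$ there is nothing to prove. Let $d\ge3$. We have
$$\Phi^T(A-A^T)\Phi=\int\Theta(t,y)\,\eta(\xi+\Phi y)\,dy,\qquad|\bar\alpha|\le C\int_0^1m\,dt\le C .$$
For a.e. $t$, (2.1) holds for all test functions at once, so we may use it with the time-dependent function $\eta(\xi+\Phi y)$. This gives
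$$|A-A^T|\le C\big(1+H+H^{1-1/d}(g^r)^{1/d}\big).$$
Combine this with (3.1), and note that $1+1/d\le p$ for $d\ge3$. If $\epsilon_0$ is small, Young's inequality yields
$$\|\Psi\|_{L^1(Q)}\le C\big(\gamma+\epsilon_0H+H^{1-1/d}\gamma^{1+1/d}\big)\le\tfrac12H+C(\gamma+\gamma^{d+1}).$$
This proves (3.4).

We record two consequences. First, (2.1) with the test function $\eta$ gives $|\alpha(t)-\bar\alpha|\le C(H+g^r(t))$. Hence
$$\int_0^1|\alpha-\bar\alpha|\,dt\le C(\beta^2+\gamma+\gamma^{2d}). \tag{3.5}$$
Second, by (2.2), (3.2) and (3.3), for a.e. $t$ and all $k\in C_c^2(B_{1/10})$ with $\int k=0$,
$$\Big|\int k\operatorname{Curl}V^r(t)\Big|\le C\|\nabla^2k\|_\infty\,H^{\frac1{d+1}}g^r(t)^{p/2}. \tag{3.6}$$

### Step 4: passing from scale $r$ to scale $\theta r$

Let $\theta<1/40$ and $V=V^r(t)$. Since $\eta$ is radial, mollification preserves affine fields, and so
$$V^{\theta r}(t,x)=\theta^{-1}\big[V(\theta x)-(V*\eta_\theta)(0)-\theta\,\nabla(V*\eta_\theta)(0)\,x\big].$$
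Let $k\in C_c^2(B_2)$ with $\|\nabla^2k\|_\infty\le1$. Then $\int V^{\theta r}(t)k=\int V\chi$, where
$$\chi=\theta^{-1}\Big[k-\Big(\int k\Big)\eta+\Big(\int xk\Big)\cdot\nabla\eta\Big]_\theta .$$
The function $\chi$ is supported in $B_{2\theta}$, its moments of order $0$ and $1$ vanish, and $\int|x|^2|\chi|\le C\theta$. By Taylor's formula, $\|\nabla^2(\chi*\eta)\|_\infty\le C\theta$. Thus
$$\Big|\int V\,(\chi*\eta)\Big|\le C\theta\|V\|_{*,2}.$$

Let $E$ be the fundamental solution of $\Delta$, and put $E^\circ=E-E*\eta$. By the mean value property, $E^\circ$ is supported in $B_{1/20}$. Moreover $\nabla E^\circ\in L^1$ and $\chi-\chi*\eta=\Delta(\chi*E^\circ)$. Since $\Delta V=\operatorname{div}\operatorname{Curl}V$,
$$\int V_i\,(\chi-\chi*\eta)=-\sum_j\int(\operatorname{Curl}V)_{ij}\;(\chi*\partial_jE^\circ).$$
The functions $\chi*\partial_jE^\circ$ belong to $C_c^2(B_{1/10})$, have integral zero, and have $C^2$ norm at most $C_\theta$. So (3.6) applies to them.

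Take the supremum over $k$, then the $L^2$ norm in time, and use (3.4). We obtain
$$\beta(\theta r)\le C\theta\,\beta+C_\theta\,(\beta^2+\gamma+\gamma^{2d})^{\frac1{d+1}}\gamma^{\frac d{d+1}},$$
where the first constant does not depend on $\theta$. Fix $\theta$ so that $C\theta\le1/16$. By Young's inequality, the second term is at most
$$\tfrac1{16}\beta+C\big(\gamma^{d/(d-1)}+\gamma+\gamma^{3d/(d+1)}\big).$$
All three exponents lie in $[1,3]$. Therefore
$$\beta(\theta r)\le\tfrac18\beta(r)+C\big(\gamma(r)+\gamma(r)^3\big)\qquad(0<r\le1). \tag{3.7}$$

### Step 5: conclusion

Iterating (3.7) gives
$$\beta(\theta^n)\le8^{-n}\beta(1)+C(\sigma_n+\sigma_n^3).$$
Also $\gamma(\theta^n)\le\sigma_n$. Choose a subsequence along which $\sigma_n\to0$, and take $r=\theta^n$. The right side of (3.5) then tends to $0$.

As $r\to0$, we have $A(t)\to\nabla u(t,X_t)$ for a.e. $t$, with $|A|\le Cm$. By dominated convergence and Gronwall's lemma, $\Phi$ converges uniformly to the fundamental matrix of $\nabla u(t,X_t)$. In the original time variable this matrix is $F_tF_{t_0}^{-1}$, where $t_0=\inf J$.

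By (3.5), the $L^1$ limit of $\alpha$ is a.e. constant. Hence $F_t^T\Omega(t,X_t)F_t$ is a.e. constant on $J$, and so on the whole time interval. Define $\Omega_0(a)$ as its time average. This proves Theorem 1. ∎

## 4. Proof of Corollary 2

The Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities give $\nabla u\in L^{4/3}_{t,x}$ and $u\in L^{4/3}_tL^4_x$. In particular, (1.3) holds.

Suppose first that $u\omega\in L^1$ and that (1.1) holds. We show that $u$ is a weak solution. In this paragraph and the next, constants may depend on the solution. Let $k$ be a smooth kernel in $L^4$ with bounded gradient. By (1.1), after a cutoff if necessary, the oscillation in time of $k*\omega(\cdot,x)$ is at most $\|\nabla k\|_\infty\|u\omega\|_{L^1}$. Its time average is at most $C\|k\|_{L^4}$. Consequently
$$|u*\eta|\le C,\qquad|(\nabla^\perp\psi)_\ell*\omega|\le C\min\{M\omega,\ell^{-3}\}\quad(\ell\le1).$$

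Since $\Delta u=\nabla^\perp\omega$, formula (1.5) gives $|u|\le C+C(M\omega)^{2/3}$. Thus $u\in L^2(0,T;L^2_{\rm loc})$. For divergence-free fields in $W^{1,4/3}_{\rm loc}\subset L^4_{\rm loc}$, the identity $\operatorname{div}(u\omega)=\operatorname{curl}\operatorname{div}(u\otimes u)$ holds by density. Every divergence-free test field in the plane is $\nabla^\perp$ of a test function. Hence (1.2) holds.

In both cases, Theorem 1 gives $\omega(t)=\omega_0\circ X_t^{-1}$ for a.e. $t$, and then $\omega_0\in L^{4/3}$. Use this formula to define $\omega(t)$ for all $t\in[0,T]$.

For $\phi\in C_c(D)$, the map $t\mapsto\phi\circ X_t$ is continuous pointwise a.e. and has constant $L^4$ norm, so it is continuous in $L^4$. Hence $\omega$ is weakly continuous in $L^{4/3}$. Its norm is constant, so it is strongly continuous. This proves (1).

For $\phi\in C_c^\infty((0,T)\times D)$,
$$\iint b(\omega)(\partial_t\phi+u\cdot\nabla\phi)\,dx\,dt=\int b(\omega_0(a))\int_0^T\frac d{dt}\phi(t,X_t(a))\,dt\,da=0,$$
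which is (2).

If $\omega_0\in L^1\cap L^\infty$, then (1) gives $\omega\in L^\infty_t(L^1\cap L^\infty)$. Solutions in this class are determined by their initial data, by Yudovich's theorem [Yu]. This proves (3). ∎

## 5. Proof of Theorem 3

Let $d\in\{2,3\}$. Let $\mathbb P$ be the Leray projector, which is bounded on $L^s$ and $W^{1,s}$ for $1<s<\infty$. Put $\mathcal E(u)=\partial_tu+\operatorname{div}(u\otimes u)$. Write $f\equiv g$ if $f$ and $g$ agree on all divergence-free fields in $C_c^\infty(\mathbb R\times\mathbb R^d)$. In particular, $\mathbb PZ\equiv Z$.

We use two classical travelling waves [La, §165]. Let $\zeta=0$ outside $B_1$. Inside $B_1$, let
$$\zeta(x)=2\Big(1-\frac{J_0(j|x|)}{J_0(j)}\Big)\quad(d=2),\qquad\zeta(x)=\frac{15}4(1-|x|^2)\quad(d=3),$$
where $J_0,J_1$ are the Bessel functions and $j$ is the first positive zero of $J_1$. The function $\zeta$ is radial and Lipschitz, and $\int\zeta=2\pi$. For a unit vector $e$, the field $U=\mathbb P(\zeta e)$ is the Lamb–Chaplygin dipole if $d=2$ and Hill's spherical vortex if $d=3$. It travels with velocity $e$:
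$$-e\cdot\nabla U+\operatorname{div}(U\otimes U)\equiv0. \tag{5.1}$$

A *stress* is a symmetric matrix field in $L^1((0,1)\times\mathbb R^d)$, extended by zero. Let $\mathcal Z$ be the space of vector fields $Z$ with compact support in $(0,1)\times\mathbb R^d$ such that $Z$ and $\nabla Z$ are bounded. Fix $1<q<p_d$, and put
$$[Z]_q=\|Z\|_{L^1_tW^{1,1}_x}+\|Z\|_{L^q_tW^{1,q}_x}.$$
We call a stress $R$ *realizable with tolerance $\tau$ and cost $m$* if, for every $\varepsilon>0$, there are $Z\in\mathcal Z$ and a stress $R'$ with
$$\mathcal E(\mathbb PZ)\equiv\operatorname{div}R',\qquad\|R'-R\|_{L^1}\le\tau+\varepsilon,\qquad\|\mathbb PZ\|_{L^2}^2\le m+\varepsilon,\qquad[Z]_q\le\varepsilon .$$
All these norms are in space-time.

When stresses are added, their tolerances and costs add. To see this, choose $Z_1$ first and $Z_2$ afterwards. The cross terms are then as small as we wish, because
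$$\big\|\,|\mathbb PZ_1|\,|\mathbb PZ_2|\,\big\|_{L^1}\le C_q\|\mathbb PZ_1\|_{L^{q/(q-1)}}[Z_2]_q . \tag{5.2}$$

**Lemma 5.** *Every stress $R$ is realizable with tolerance $0$ and cost $C\|R\|_{L^1}$, where $C$ does not depend on $q$.*

**Proof.** Fix a smooth function $S$ with $S=0$ on $(-\infty,0]$ and $S=1$ on $[1,\infty)$. For a unit vector $e$ and $0<\kappa<1$, put
$$\Xi(x)=\int_0^1S'(s)^2\,\zeta_{\kappa^2}(x-\kappa S(s)e)\,ds .$$
This function is supported in $B_{2\kappa}$ and satisfies $\|\Xi\|_{L^1}\le C$. Its integral $c_0>0$ does not depend on $\kappa$.

*Step 1: one vortex.* Let $m>0$ and $0<\ell<\kappa^2$. Set
$$t_\ell=\frac{\ell^d\kappa^2}m,\qquad h(t)=\kappa S(t/t_\ell),\qquad Z^0=\dot h\,\ell^d\zeta_\ell(x-he)\,e .$$
Then $W=\mathbb PZ^0=\dot h\,U((x-he)/\ell)$ vanishes for $t\notin[0,t_\ell]$. By (5.1),
$$\mathcal E(W)\equiv\ddot h\,\ell^d\zeta_\ell(x-he)\,e .$$
Scaling gives $\|W\|_{L^2}^2=Cm$ and $\ell^d\int|\ddot h|\,dt=Cm/\kappa$. For $s\in\{1,q\}$ it also gives
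$$\|Z^0\|_{L^s_tW^{1,s}_x}^s\le C_s\ell^{d-s}\kappa^st_\ell^{1-s}=C_{s,m,\kappa}\,\ell^{2d-(d+1)s}\longrightarrow0\quad\text{as }\ell\to0. \tag{5.3}$$
This is the only place where $q<p_d$ is used.

By Newton's theorem, $\zeta_\ell-\zeta_{\kappa^2}=\Delta\phi$ for a radial $\phi$ supported in $\overline B_{\kappa^2}$, with $|\nabla\phi|\le C|x|^{1-d}$. Thus $\|\nabla\phi\|_{L^1}\le C\kappa^2$. Moreover,
$$e\,\Delta\phi\equiv\operatorname{div}(e\otimes\nabla\phi+\nabla\phi\otimes e).$$
It follows that, for a symmetric $R^0$,
$$\mathcal E(W)\equiv f+\operatorname{div}R^0,\qquad f=\ddot h\,\ell^d\zeta_{\kappa^2}(x-he)\,e,\qquad\|R^0\|_{L^1}\le C\kappa m .$$
Uniformly in $\ell$, the force $f$ satisfies
$$\int\|f(t)\|_{W^{1,\infty}}\,dt\le C_\kappa m,\qquad\int f\,dt=\operatorname{div}(m\,\Xi\,e\otimes e). \tag{5.4}$$
The identity follows by integrating by parts in time.

*Step 2: a train of vortices.* Let
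$$R=c\,1_I(t)\,\Xi(x-x_0)\,e\otimes e,$$
where $c>0$ and $I\subset(0,1)$ is a compact interval. Divide $I$ into $n$ equal intervals. At the start of each, launch from $x_0$ the vortex of Step 1 with $m=c|I|/n$. Take $\ell$ so small that $t_\ell<|I|/n$. The vortices are then active at disjoint times. Let $Z^0,W,f,R^0$ now denote the sums over all of them.

Define
$$Z^1(t)=\int_0^t(\operatorname{div}R-f)\,dt',\qquad z=\mathbb PZ^1 .$$
By (5.4), $Z^1$ vanishes at the endpoints of all $n$ intervals. It is supported in $I\times B_{2\kappa}(x_0)$, and $\|Z^1\|_{L^\infty_tW^{1,\infty}_x}\le C_\kappa c|I|/n$, uniformly in $\ell$. We have
$$\mathcal E(W+z)\equiv\operatorname{div}\big(R+R^0+W\otimes z+z\otimes W+z\otimes z\big),$$
with $\|W\|_{L^2}^2\le Cc|I|$ and $\|R^0\|_{L^1}\le C\kappa c|I|$. Choose $n$ large, and then choose $\ell$ small using (5.3). This shows that $R$ is realizable with tolerance $C\kappa c|I|$ and cost $Cc|I|$.

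*Step 3: general stresses.* Let $a\ge0$ belong to $L^1((0,1)\times\mathbb R^d)$. As $\kappa\to0$, the spatial convolution $c_0^{-1}a*\Xi$ tends to $a$ in $L^1$. For fixed $\kappa$, this convolution is an $L^1$ limit of finite sums
$$\sum_ic_i1_{I_i}(t)\,\Xi(x-x_i),\qquad c_i>0,\qquad\sum_ic_i|I_i|\le C\|a\|_{L^1}.$$
By Step 2 and additivity, $a\,e\otimes e$ is realizable with cost $C\|a\|_{L^1}$ and arbitrarily small tolerance, hence with tolerance $0$.

Scalar multiples of $\mathrm{Id}$ are realized by $Z=0$, since their divergence is a gradient. If $e,e_2,\dots,e_d$ is an orthonormal basis, then
$$-e\otimes e=\sum_{i\ge2}e_i\otimes e_i-\mathrm{Id}.$$
So the sign condition on $a$ can be dropped. Finitely many matrices $e\otimes e$ span the symmetric matrices, and the lemma follows. ∎

**End of the proof of Theorem 3.** Choose a symmetric $B\in C_c^\infty((0,1)\times\mathbb R^d)$ such that $Z_0=\operatorname{div}B$ has $\|\operatorname{Curl}Z_0\|_{L^1}$ large. Then $u_0=\mathbb PZ_0$ satisfies $\mathcal E(u_0)\equiv\operatorname{div}R_0$, with the stress $R_0=\partial_tB+u_0\otimes u_0$.

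Fix exponents $q_n\in(1,p_d)$ increasing to $p_d$. Suppose that $u_{n-1}\in\mathbb P\mathcal Z$ satisfies $\mathcal E(u_{n-1})\equiv\operatorname{div}R_{n-1}$. Apply Lemma 5 to $-R_{n-1}$ with $q=q_n$, and use (5.2) for the cross terms. We obtain $Z_n\in\mathcal Z$ and a stress $R_n$ such that $u_n=u_{n-1}+\mathbb PZ_n$ satisfies
$$\mathcal E(u_n)\equiv\operatorname{div}R_n,\qquad\|R_n\|_{L^1}\le4^{-n},\qquad\|\mathbb PZ_n\|_{L^2}^2\le C\|R_{n-1}\|_{L^1}+4^{-n},\qquad[Z_n]_{q_n}\le2^{-n}.$$

The sequence $u_n$ converges in $L^2(\mathbb R\times\mathbb R^d)$. Its limit $u$ is a weak solution that vanishes for $t\notin[0,1]$. By interpolation, $\sum Z_n$ converges in $L^q_tW^{1,q}_x$ for every $1\le q<p_d$. Since $\operatorname{Curl}\mathbb PZ=\operatorname{Curl}Z$, this gives the stated integrability. Finally,
$$\|\operatorname{Curl}u-\operatorname{Curl}Z_0\|_{L^1}\le C\sum_{n\ge1}2^{-n}\le C,$$
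so $u\ne0$ by the choice of $Z_0$. ∎
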